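\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title[Automorphisms of $\A^3$ and Sarkisov links]{Biregular versus
birational geometry of affine space: automorphisms of $\A^3$ which do not
factor through its Mori fiber completions}
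\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every automorphism of the affine plane is a composition of Sarkisov links
between Mori fiber spaces containing the plane. We show that this fails for
$\A^3$, even if log terminal singularities are allowed. Moreover, for every $k$
we give an explicit automorphism of $\A^3$ all of whose Sarkisov factorizations
pass through a Mori fiber space on which more than $k$ surfaces of $\A^3$ are
contracted. The obstruction is stronger than wildness: the Nagata automorphism
does factor through completions of $\A^3$.
\end{abstract}
\maketitle

\section*{Introduction}

The Sarkisov Program \cite{Co,HM} decomposes a birational map between Mori
fiber spaces into elementary links. It applies in particular to a polynomial
automorphism of the complex affine space $\A^n$, viewed as a birational self-map
of $\PP^n$. To study $\Aut(\A^n)$ in this way, one would like every variety in
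the decomposition to be a completion of $\A^n$, so that all the modifications
take place at infinity. For $n=2$ this can be achieved, and it gives a proof of
Jung's theorem (see the argument of Takahashi in \cite{Ma}).

The hope of treating $\Aut(\A^3)$ by such a program goes back to Bruno and
Matsuki \cite{BM}. It is the motivation given by Dubouloz and Kishimoto
\cite{DK} for the study of completions of $\A^3$ into Mori fiber spaces, many
more of which have been found since \cite{DKP,DKN}. Two negative results are
recorded by Dubouloz and Lamy \cite{DL}. For some affine surfaces other than
$\A^2$, no factorization preserves the surface. For some automorphisms of
$\A^3$, the factorization produced by the usual algorithm does not preserve
$\A^3$. The latter fact does not decide the question, because Sarkisov
factorizations are far from unique, and the completions of $\A^3$ through which
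another one might pass form an unbounded and unclassified collection. The
existence of wild automorphisms \cite{SU} does not decide it either, as we will
see.

In this article we prove that no version of the Sarkisov Program preserves
$\A^3$, and that the failure is unbounded. Fix an integer $k\geq0$ and consider
the following elements of $\C[x,y,z]$:
\[
t=xz-y^9,\qquad a=(t^{k+4}-1)^7,\qquad u=ay+x^4,\qquad w=\frac{u^9+a^9t}{x}.
\]
There is a locally nilpotent derivation $\partial$ of $\C[x,y,z]$ with
$\partial t=\partial w=0$ and $\partial u=aw$. It is an instance of
Freudenburg's local slice construction \cite{Fr}. Let
$(g_\lambda)_{\lambda\in\C}$ be its flow. Our results in dimension three are the
following.

\begin{thm*}
Let $\lambda\neq0$, and view $g_\lambda\in\Aut(\A^3)$ as a birational self-map
of $\PP^3$.

a) In every factorization of $g_\lambda$ into Sarkisov links, there is a Mori
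fiber space $X$ such that the induced map $\A^3\dashrightarrow X$ contracts more
than $k$ irreducible surfaces.

b) There is no factorization of $g_\lambda$ into links preserving $\A^3$, even
if the varieties involved are allowed to have arbitrary $\Q$-factorial klt
singularities.

c) The automorphisms which factor into Sarkisov links preserving $\A^3$ form a
subgroup of uncountable index in $\Aut(\A^3)$. It contains all tame
automorphisms and the Nagata automorphism. For no integer $d$ is $\Aut(\A^3)$
generated by this subgroup and the automorphisms of degree at most $d$.
\end{thm*}

No assumption is made on the boundaries of the completions. In dimension
$n\geq4$ we obtain a) and b) for factorizations in which the number of
horizontal divisors at infinity is bounded in advance (Theorem \ref{thm:main}).
We do not know whether this restriction can be removed.

The proof does not classify completions. It attaches a sign to Mori fiber spaces
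birational to $\A^3$. On the generic fiber of $t$, the function $u$ defines a
conic fibration with nine degenerate fibers, and the sign records which half of
these fibers carries more of a suitable ample divisor. The automorphism
$g_\lambda$ reverses the sign. Following a chain of links by a path of divisors,
as in \cite{HM}, one therefore meets a divisor $H$ which is evenly distributed.
The nine fibers force $K+H$ to be effective on the generic fiber of $t$. Weak
positivity spreads this to an effective divisor on the threefold, and that
divisor has to contain the surfaces $\{a=0\}$ with large multiplicity. This is
incompatible with the link unless many surfaces have been contracted. The use of
degenerate conics to make an adjoint divisor effective is due to Sarkisov
\cite{Sa}. The idea that conic bundle links with a complicated center cannot be
bypassed comes from work of Blanc, Lamy and Zimmermann \cite{BLZ} and of
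Schneider \cite{Sc} on Cremona groups.

\section{Models of affine space and Sarkisov links}

\subsection{Models}

We work over $\C$. A \emph{model} of $\A^n$ is a normal projective variety $X$
with a birational map $\A^n\dashrightarrow X$. It is a \emph{completion} if this
map is an open immersion. For $g\in\Aut(\A^n)$, we write $\PP^n_g$ for the
completion given by $g$ followed by the standard inclusion in $\PP^n$.

Prime divisors on different models are identified when they define the same
valuation. A prime divisor of $X$ is \emph{exterior} if it is not a divisor of
$\A^n$. We denote by $k(X)$ the number of prime divisors of $\A^n$ which are not
divisors of $X$, that is, which are contracted. If $X$ is $\Q$-factorial,
computing the Picard number of a common resolution of $X$ and $\PP^n$ in two
ways gives
\begin{equation}\label{eq:count}
\#\{\text{exterior divisors of }X\}=\rho(X)+k(X).
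\end{equation}

A \emph{klt Mori fiber space} is a $\Q$-factorial klt model $X$ with a
contraction $\pi:X\to B$ such that $\dim B<n$, $\rho(X/B)=1$ and $-K_X$ is
$\pi$-ample. A prime divisor of $X$ is \emph{horizontal} if it dominates $B$,
and \emph{vertical} otherwise. We denote by $h(X)$ the number of horizontal
exterior divisors. For a $\Q$-divisor $L$ on $X$, define $\mu_X(L)\in\Q$ by
\[
L\equiv_B-\mu_X(L)K_X .
\]
If $L$ is effective, then $\mu_X(L)\geq0$, with equality exactly when all
components of $L$ are vertical. If $L$ is a $\Q$-Cartier divisor on another
model, we define $\mu_X(L)$ by pulling $L$ back to a common resolution and
pushing it down to $X$.

\subsection{Links}\label{sub:links}

The following definition covers the four usual types of links.

\begin{defn}\label{def:link}
A \emph{klt link} between klt Mori fiber spaces $X\to B$ and $X'\to B'$ consists
of contractions $B\to T\leftarrow B'$ and a diagram over $T$
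\[
Y_0\leftarrow Z_0\to Y_1\leftarrow Z_1\to\cdots\leftarrow Z_s\to Y_{s+1}
\]
with the following properties.

a) Each $Z_j$ is a $\Q$-factorial klt model with $\rho(Z_j/T)=2$, and the two
arrows leaving it contract its two extremal rays over $T$.

b) For $1\leq j\leq s$, the diagram $Z_{j-1}\to Y_j\leftarrow Z_j$ is a flip, a
flop or an antiflip.

c) Either $Y_0=X$, $B=T$ and $Z_0\to X$ is divisorial, or $Z_0=X$ and $Y_0=B$.
The same alternative holds at the other end for $X'\to B'$.

It is a \emph{Sarkisov link} if $X$, $X'$ and the $Z_j$ are terminal. It
\emph{preserves} $\A^n$ if they are all completions. A \emph{factorization} of
$g\in\Aut(\A^n)$ is a chain of links from $\PP^n_{\mathrm{id}}$ to $\PP^n_g$,
isomorphic models being identified.
\end{defn}

We recall two standard properties of this two-ray game. Let $G$ be the
exceptional divisor of $Z_0\to X$ in the first case of c), and the pull-back of
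an effective ample divisor on $B$ in the second. Define $G'$ similarly. Then
$\mu_X(G)=\mu_{X'}(G')=0$. In the plane $N^1(Z_j/T)_{\mathbb R}$, which is
independent of $j$, the ray of $G$, the nef cones of $Z_0,\dots,Z_s$ and the ray
of $G'$ appear in this order inside the half-plane $\mu_X\geq0$. A nef and big
divisor $H$ on $Z_j$ has $\mu_X(H)>0$ and $\mu_{X'}(H)>0$, so $G$ and $G'$ lie
strictly on opposite sides of the line spanned by $H$. Hence every class in this
plane can be written as
\begin{equation}\label{eq:cone}
\alpha H+\gamma G\quad\text{or}\quad\alpha H+\gamma G',
\qquad\text{with }\alpha\in\mathbb{R}\text{ and }\gamma\geq0.
\end{equation}

Secondly, each $Z_j$ is \emph{of Fano type} over $T$: there is a klt pair
$(Z_j,\Delta)$ with $-(K_{Z_j}+\Delta)$ ample over $T$. Indeed, the
anti-canonical class has $\mu_X=\mu_{X'}=1$, so it lies strictly between $G$ and
$G'$. Either it is nef and big over $T$ on one of the $Z_i$, or, up to symmetry,
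$Z_0\to X$ is divisorial and $K_{Z_0}+\gamma G$ is the pull-back of $K_X$ for
some $\gamma\geq0$. In both cases one of the $Z_i$ is of Fano type over $T$, and
this property is preserved by small modifications.

The next lemma is the only step in the obstruction which is special to dimension
three.

\begin{lem}\label{lem:three}
Let $n=3$, and consider a chain of klt links starting from some $\PP^3_g$. If
all its Mori fiber spaces satisfy $k(X)\leq k$, then they all satisfy
$h(X)\leq k+3$.
\end{lem}

\begin{proof}
We argue by induction along the chain, starting with $h(\PP^3_g)=1$. Consider a
link from $X$ to $X'$ over $T$. If $\dim T\leq1$, then
$\rho(X')\leq\rho(T)+2\leq3$, and $h(X')\leq k+3$ by \eqref{eq:count}. If
$\dim T=2$, then $B$ and $B'$ are birational to $T$. The generic fibers of
$X\to B$ and $X'\to B'$ are then the same regular projective curve over $\C(T)$.
So $X$ and $X'$ have the same horizontal divisors, and $h(X')=h(X)$.
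\end{proof}

\section{An additive group action and a conic fibration}

\subsection{The automorphisms}

Fix integers $n\geq3$, $N\geq2$ and $m\geq7$. In the ring
$\OO(\A^n)=\C[x,y,z,t_2,\dots,t_{n-2}]$ put
\[
t_1=xz-y^9,\qquad a=\prod_{i=1}^{n-2}(t_i^N-1)^m,\qquad u=ay+x^4,\qquad
w=\frac{u^9+a^9t_1}{x}.
\]
Write $t=(t_1,\dots,t_{n-2})$ and $\K=\C(t)$. The identity
$w=a^9z+(u^9-(u-x^4)^9)/x$ shows that $w$ is a polynomial and that
\[
\OO(\A^n)[a^{-1}]=\C[t,a^{-1}][x,u,w]/(xw-u^9-a^9t_1).
\]
This ring has a locally nilpotent derivation $\partial$ defined by
\[
\partial t_i=\partial w=0,\qquad\partial u=aw,\qquad\partial x=9au^8 .
\]
The elements $\partial y=w-36x^3u^8$ and
$x\,\partial z=9y^8\partial y-z\,\partial x$ are polynomials. Since $x$ is prime
to $a$, so is $\partial z$. Thus $\partial$ preserves $\OO(\A^n)$, and we define
$g_\lambda\in\Aut(\A^n)$ by $g_\lambda^*=\exp(\lambda\partial)$.

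The functions $(t,u,x)$ generate the field $\C(\A^n)$, so they define a model
$V=(\PP^1)^n$. A general fiber $C$ of $(t,u):\A^n\to\A^{n-1}$ is a punctured
affine line with coordinate $x$. We write $\overline C$ for its closure in any
model. Let $V_1$ be the blow-up of $V$ along the closure of
$\{x=u^9+a^9t_1=0\}$.

\subsection{The balance of a polarization}\label{sub:balance}

By a \emph{polarization} we mean a semiample and big $\Q$-divisor $H$ on some
model, identified with its pull-backs to higher models. Choose a smooth model
$W$ which carries $H$ and dominates $V_1$. Let $S$ be the geometric generic
fiber of $t:W\to(\PP^1)^{n-2}$. It is a smooth projective surface over
$\overline\K$, with a $\PP^1$-fibration $u:S\to\PP^1$ whose fiber class we again
denote by $\overline C$. It dominates the blow-up of $\PP^1\times\PP^1$ at the
nine points $p_1,\dots,p_9$ where $x=u^9+a^9t_1=0$. The total transforms
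$R_1,\dots,R_9$ of the nine exceptional curves satisfy
\begin{equation}\label{eq:R}
R_j^2=K_S\cdot R_j=-1,\qquad R_j\cdot\overline C=0,\qquad
R_j\cdot R_l=0\quad(j\neq l).
\end{equation}
They are Galois conjugate, because $u^9+a^9t_1$ is irreducible over $\K$. So
$H\cdot R_j$ does not depend on $j$.

\begin{defn}
We put $\deg H=H\cdot\overline C>0$ and $\mult H=H\cdot R_j$. The \emph{balance}
of $H$ is
\[
\beta(H)=2\mult H-\deg H .
\]
We say that $H$ is \emph{balanced} if $\deg H=2$ and $\beta(H)=0$.
\end{defn}

These numbers are independent of $W$ and linear in $H$.

\begin{lem}\label{lem:signs}
Let $H_\lambda$ be the hyperplane class of $\PP^n_{g_\lambda}$. Then
$\beta(H_0)<0$, and $\beta(H_\lambda)>0$ for $\lambda\neq0$.
\end{lem}

\begin{proof}
Grade the domain $\K[x,u,w]$ by giving $x,u,w$ the weights $-1,0,1$. Consider a
linear system spanned by $1$ and finitely many elements of this ring. Let $p$
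and $-p'$ be the highest and lowest weights occurring in its generators. After
multiplication by $x^p$, these become polynomials in $\K[u,x]$ with no common
factor. Their maximal degree in $x$ is $p+p'$, and their minimal multiplicity at
$p_j$ is $p$. The balance of the system is therefore $p-p'$.

The relations $ay=u-x^4$ and $xz=y^9+t_1$ show that the lowest and highest
weights of $x$, $y$, $z$ are $(-1,-1)$, $(-4,0)$, $(-35,1)$. So
$\beta(H_0)=1-35$. For $\lambda\neq0$ we have $g_\lambda^*u=u+\lambda aw$ and
$w\,g_\lambda^*x=(u+\lambda aw)^9+a^9t_1$. The same two relations now give the
pairs $(-1,8)$, $(-4,32)$, $(-35,280)$ for $g_\lambda^*x$, $g_\lambda^*y$,
$g_\lambda^*z$. So $\beta(H_\lambda)=280-35$.
\end{proof}

\subsection{Pluricanonical forms along the hypersurface $a=0$}

For $1\leq i\leq n-2$ and $c^N=1$, let $E_{i,c}$ be the prime divisor
$\{t_i=c\}$ of $\A^n$, and let $E'_{i,c}$ be the prime divisor $\{t_i=c\}$ of
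$V$. They are different: the map $\A^n\to V$ contracts $E_{i,c}$ into the locus
$u=x^4$ of $E'_{i,c}$.

Let $\Omega$ be a nonzero rational $r$-canonical form. For a prime divisor $D$
on any model, put $o_D(\Omega)=\ord_D(\Omega)/r$. Let $r\nu(\Omega)$ be the
degree of the restriction to a general curve $C$ of the polar divisor of
$\Omega$ on $\A^n$.

\begin{lem}\label{lem:slope}
For $E=E_{i,c}$ and $E'=E'_{i,c}$ we have
\[
o_E(\Omega)\geq o_{E'}(\Omega)+m\Bigl(1-\frac{\nu(\Omega)}{4}\Bigr).
\]
\end{lem}

\begin{proof}
Up to sign, the standard volume form of $\A^n$ is
\[
\omega=\frac{dx\wedge du\wedge dt_1\wedge\dots\wedge dt_{n-2}}{ax},
\]
so $\ord_E\omega=0$ and $\ord_{E'}\omega=-m$. Call \emph{width} of a nonzero
Laurent polynomial in $x$ the difference between its highest and lowest
exponents. Write $\Omega=(\varphi/\psi)\,\omega^{r}$ with $\varphi,\psi$ coprime
in $\C[t,u,x^{\pm1}]$. Then $\psi$ has width $r\nu(\Omega)$.

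Expand a nonzero $P\in\C[t,u,x^{\pm1}]$ as
\[
P=\sum_jP_j(t,x)(u-x^4)^j=\sum_jP_j(t,x)a^jy^j,
\]
and let $d_j$ be the order of $P_j$ along $t_i=c$. Since
$\OO(\A^n)[x^{-1}]=\C[t,x^{\pm1},y]$, we have
\[
\ord_{E'}P=\min_jd_j,\qquad\ord_EP=\min_j(d_j+mj).
\]
Let $j_0$ be the smallest index at which $d_j$ is minimal. The reduction of
$(t_i-c)^{-d_{j_0}}P$ modulo $t_i-c$ is nonzero and divisible by
$(u-x^4)^{j_0}$. So $P$ has width at least $4j_0$, and
\[
0\leq\ord_EP-\ord_{E'}P\leq mj_0\leq\frac m4\,\mathrm{width}(P).
\]
Apply the lower bound to $\varphi$ and the upper bound to $\psi$.
\end{proof}

\begin{lem}\label{lem:fano}
Let $p:Z\to T$ be a $\Q$-factorial model of Fano type over $T$. Assume that some
$E_{i,c}$ is a divisor of $Z$, that $\A^n\dashrightarrow Z$ is an open immersion
near a general curve $C$, and that $p$ contracts $\overline C$. Then
$-K_Z\cdot\overline C>2$.
\end{lem}

\begin{proof}
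There is a klt pair $(Z,\Delta)$ with $K_Z+\Delta\sim_\Q p^*A$ for some ample
divisor $A$ on $T$. Choose $A$ effective, with support not containing
$p(E_{i,c})$. Let $\Omega$ be an $r$-canonical form with divisor
$r(p^*A-\Delta)$ on $Z$. Then $o_{E_{i,c}}(\Omega)\leq0$, and
$o_{E'_{i,c}}(\Omega)>-1$ because the pair is klt. Moreover
$\nu(\Omega)\leq\Delta\cdot\overline C=-K_Z\cdot\overline C$. If this number
were at most $2$, Lemma \ref{lem:slope} would give $0>-1+m/2$, which is false.
\end{proof}

\section{Balanced polarizations on Mori fiber spaces}

We write $F_i$ and $F_u$ for the polar divisors of $t_i$ and $u$ on any model,
and we put $F=\sum_iF_i$. A $\Q$-divisor is \emph{$\Q$-effective} if it is
$\Q$-linearly equivalent to an effective one.

\begin{defn}
A klt Mori fiber space $X\to B$ is \emph{admissible} if $k(X)<N$ and $h(X)<N$.
\end{defn}

The following inequality is the heart of the argument.

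\begin{prop}\label{prop:key}
Let $X\to B$ be admissible and let $H$ be a balanced polarization. Then
\[
\mu_X(H)\geq1+\Bigl(\frac m2-3\Bigr)\mu_X(F)\qquad\text{and}\qquad\mu_X(H)>1.
\]
\end{prop}

\begin{proof}
Let $W$ be a smooth model which carries $H$ and dominates $V_1$, $X$ and
$\PP^n_{\mathrm{id}}$. All the $E_{i,c}$ and $E'_{i,c}$ are divisors of $W$. The
map $\A^n\dashrightarrow W$ is an open immersion outside a subset of codimension
at least two, hence near a general $C$.

By Lemma \ref{lem:surface} below, $K_W+H$ is $\Q$-effective on the generic fiber
of $t:W\to(\PP^1)^{n-2}$. The divisor $F$ is the pull-back of an ample divisor
on $(\PP^1)^{n-2}$, and $-2F$ is the pull-back of a canonical divisor. Lemma
\ref{lem:weak} below thus gives an effective $\Q$-divisor
\[
\Theta\sim_\Q K_W+H+3F .
\]
Choose an effective $\Delta\sim_\Q H$ whose support contains no $E'_{i,c}$. Let
$\Omega$ be an $r$-canonical form with divisor $r(\Theta-\Delta-3F)$ on $W$.
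Then $o_{E'_{i,c}}(\Omega)\geq0$ and
$\nu(\Omega)\leq(\Delta+3F)\cdot\overline C=2$. Lemma \ref{lem:slope} gives
\begin{equation}\label{eq:theta}
\Theta\geq\frac m2\sum_{i,c}E_{i,c}.
\end{equation}

Fix $i$. A prime divisor is a zero of $t_i-c$ for at most one value of $c$.
Since $h(X)<N$, there is an $N$-th root of unity $c_i$ such that $t_i-c_i$
vanishes along no horizontal exterior divisor of $X$. The divisor of zeros of
$t_i-c_i$ on $X$ is then the push-forward of $E_{i,c_i}$, possibly zero, plus a
vertical divisor. Hence $\mu_X(E_{i,c_i})=\mu_X(F_i)$. Applying $\mu_X$ to
\eqref{eq:theta}, we get
\[
-1+\mu_X(H)+3\mu_X(F)\geq\frac m2\,\mu_X(F),
\]
which is the first inequality.

Now suppose that $\mu_X(H)\leq1$. As $m\geq7$, we get $\mu_X(F)=0$. So no $t_i$
has a horizontal pole, and $\K\subset\C(B)$. By Lemma \ref{lem:surface},
\[
K_W+H-\tfrac14F_u\sim_\Q\Theta'+\Xi,
\]
where $\Theta'$ is effective and no component of $\Xi$ dominates
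$(\PP^1)^{n-2}$. The components of $\Xi$ define valuations which are nontrivial
on $\K$, hence on $\C(B)$. Thus $\mu_X(\Xi)=0$, and
$\frac14\mu_X(F_u)\leq\mu_X(H)-1\leq0$. This shows that $u\in\C(B)$.

The field $\C(t,u)$ has transcendence degree $n-1$ and is algebraically closed
in $\C(X)$, so $\C(B)=\C(t,u)$. Therefore $\A^n\dashrightarrow X$ is an open
immersion near a general $C$, and $\overline C$ is a general fiber of $X\to B$.
In particular $-K_X\cdot\overline C=2$. Since $k(X)<N$, some $E_{1,c}$ is a
divisor of $X$. This contradicts Lemma \ref{lem:fano}.
\end{proof}

It remains to establish the two effectivity statements used above.

\begin{lem}\label{lem:surface}
If $H$ is balanced and $W$ is as in \S\ref{sub:balance}, then
$K_W+H-\frac14F_u$ is $\Q$-effective on the generic fiber of $t$.
\end{lem}

\begin{proof}
By flat base change we may work on the geometric generic fiber $S$, where $F_u$
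has class $\overline C$. A reducible fiber of a $\PP^1$-fibration has canonical
degree $-2$, so the multiplicities of its $(-1)$-curves add up to at least $2$.
As $H$ is nef of degree $2$, one of these curves has $H$-degree at most $1$.
Contract it. The image of $H$ is still nef, so we can repeat this until we reach
a Hirzebruch surface $S_0$.

Let $e_i$ be the total transforms on $S$ of the contracted curves, and put
$m_i=H\cdot e_i\in[0,1]$. Omitting pull-backs, there is $b\in\Q$ such that
\[
H\sim_\Q-K_{S_0}+b\,\overline C-\sum m_ie_i,\qquad
K_S+H\sim_\Q b\,\overline C+\sum(1-m_i)e_i .
\]
The orthogonal complement of $\overline C$ in $\mathrm{Pic}(S)$ is spanned by
$\overline C$ and the $e_i$. By \eqref{eq:R}, the class of each $R_j$ is thus
$e_i$ or $\overline C-e_i$ for some $i$, and distinct $j$ give distinct $i$.
Since $H\cdot R_j=1$, at least nine of the $m_i$ are equal to $1$. Therefore
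\[
0\leq H^2=8+4b-\sum m_i^2\leq4b-1,
\]
and $b\geq\frac14$.
\end{proof}

The second statement is a standard consequence of twisted weak positivity, due
to Viehweg \cite{Vi} and Campana \cite{Ca}. We use that theorem in the form of
\cite[Theorem 1.1]{Fu}: if $f:W\to Y$ is a surjective morphism of smooth
projective varieties, $(W,\Delta)$ is log canonical and $r(K_W+\Delta)$ is
Cartier, then $\mathcal F=f_*\OO_W(r(K_{W/Y}+\Delta))$ is weakly positive. That
is, for every ample $A$ and every integer $\alpha>0$, there is $\gamma>0$ such
that $(S^{\alpha\gamma}\mathcal F)^{\vee\vee}\otimes\OO_Y(\gamma A)$ is
generically generated by global sections.

\begin{lem}\label{lem:weak}
Let $f:W\to Y$ be a contraction of smooth projective varieties. Let $H$ be a
semiample $\Q$-divisor on $W$ such that $K_W+H$ is $\Q$-effective on the generic
fiber. Then $K_{W/Y}+H+f^*A$ is $\Q$-effective for every ample divisor $A$ on
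$Y$.
\end{lem}

\begin{proof}
By flattening and resolution \cite[Lemma 7.3]{Vi}, there are birational
morphisms $\sigma:W'\to W$ and $\tau:Y'\to Y$ from smooth projective varieties,
and a lift $f':W'\to Y'$ of $f$, such that every prime divisor of $W'$ whose
image in $Y'$ has codimension at least two is $\sigma$-exceptional. (Nothing is
needed when $Y$ is a curve.)

Choose $\Delta\sim_\Q\sigma^*H$ with $(W',\Delta)$ klt, and an ample divisor
$A'$ on $Y'$. For sufficiently divisible $r$, the sheaf
$f'_*\OO_{W'}(r(K_{W'/Y'}+\Delta))$ is nonzero and weakly positive. So for every
integer $\alpha>0$, the divisor
\[
K_{W'/Y'}+\Delta+\tfrac1{r\alpha}f'^*A'
\]
is $\Q$-linearly equivalent to one which is effective over the complement of a
subset of codimension at least two in $Y'$. Its push-forward to $W$ is therefore
$\Q$-effective. Finally, $K_{Y'/Y}$ is effective, and
$\tau^*A-\frac1{r\alpha}A'$ is $\Q$-effective for large $\alpha$. Adding their
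pull-backs and pushing forward to $W$ gives the assertion.
\end{proof}

\section{The obstruction to factorization}

We now turn the balance into a sign which is constant along links. When a base
$T$ is a point, its ample divisors are understood to be zero.

\begin{lem}\label{lem:sign}
Let $p:Z\to T$ be either an admissible Mori fiber space $X\to B$, or one of the
morphisms $Z_j\to T$ in a klt link between admissible Mori fiber spaces $X$ and
$X'$. Assume that $Z$ is terminal or is a completion. Let $H,H'$ be
polarizations on $Z$. Then there is $M_0$ such that, for all integers
$M,M'\geq M_0$ and all ample Cartier divisors $A,A'$ on $T$, the numbers
\[
\beta(H+Mp^*A)\qquad\text{and}\qquad\beta(H'+M'p^*A')
\]
are nonzero and have the same sign.
\end{lem}

\begin{proof}
Take $M_0=2\max(\mu_X(H),\mu_X(H'))$. If the conclusion fails, some rational
convex combination $L$ of the two divisors has $\beta(L)=0$. Then
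$\widetilde L=2L/\deg L$ is balanced. We show that $\mu_X(\widetilde L)\leq1$ or
$\mu_{X'}(\widetilde L)\leq1$, contradicting Proposition \ref{prop:key}.

If $p$ does not contract $\overline C$, then $\deg L\geq M_0$. Since $\mu_X$
vanishes on pull-backs from $T$, we have $\mu_X(L)\leq M_0/2$, and so
$\mu_X(\widetilde L)\leq1$.

Suppose that $p$ contracts $\overline C$. Then $-K_Z\cdot\overline C\geq2$. For
a completion, this follows from Lemma \ref{lem:fano}. For terminal $Z$, take a
resolution $\sigma:W\to Z$ dominating $V$. Then $K_W\cdot\overline C=-2$, and
$K_W-\sigma^*K_Z$ is effective, which gives the bound. In both cases
\[
(K_Z+\widetilde L)\cdot\overline C\leq0 .
\]
If $p$ is the Mori fiber space $X\to B$, this says that
$\mu_X(\widetilde L)\leq1$. In the case of a link, by \eqref{eq:cone} and
symmetry we may write $K_Z+\widetilde L\equiv_T\alpha L+\gamma G$ with
$\gamma\geq0$. As $G\cdot\overline C\geq0$ and $L\cdot\overline C>0$, we get
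$\alpha\leq0$. Hence $\mu_X(\widetilde L)-1=\alpha\mu_X(L)\leq0$.
\end{proof}

We denote this common sign by $\varepsilon(Z/T)\in\{\pm1\}$.

\begin{prop}\label{prop:invariance}
Let $X\to B$ and $X'\to B'$ be admissible Mori fiber spaces, joined either by a
Sarkisov link or by a klt link preserving $\A^n$. Then
$\varepsilon(X/B)=\varepsilon(X'/B')$.
\end{prop}

\begin{proof}
For $1\leq j\leq s$, an ample divisor on $Y_j$ defines the same polarization on
$Z_{j-1}$ and on $Z_j$. So $\varepsilon(Z_j/T)$ does not depend on $j$. By
symmetry, it remains to show that $\varepsilon(X/B)=\varepsilon(Z_0/T)$.

If $Z_0\to X$ is divisorial, then $B=T$, and we use an ample divisor on $X$ in
the same way. Otherwise $Z_0=X$. Let $H$ be ample on $X$, and let $A_B$ and
$A_T$ be the pull-backs of ample Cartier divisors on $B$ and $T$. For every
integer $l\geq0$, the divisor $A_B+lA_T$ comes from an ample Cartier divisor on
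$B$. So for a fixed large $M$, the balance of
\[
H+M(A_B+lA_T)=(H+MA_B)+MlA_T
\]
has sign $\varepsilon(X/B)$ for all $l$. For large $l$ it also has sign
$\varepsilon(Z_0/T)$.
\end{proof}

\begin{thm}\label{thm:main}
Let $n\geq3$, $N\geq2$, $m\geq7$ and $\lambda\neq0$. Consider a factorization of
$g_\lambda\in\Aut(\A^n)$ in which each link is either a Sarkisov link or a klt
link preserving $\A^n$. Then one of its Mori fiber spaces satisfies $k(X)\geq N$
or $h(X)\geq N$. If $n=3$ and $N\geq4$, one of them satisfies $k(X)>N-4$.
\end{thm}

\begin{proof}
If all the Mori fiber spaces were admissible, Proposition \ref{prop:invariance}
would give $\varepsilon(\PP^n_{\mathrm{id}})=\varepsilon(\PP^n_{g_\lambda})$.
These are the signs of $\beta(H_0)$ and $\beta(H_\lambda)$, which are opposite
by Lemma \ref{lem:signs}. If $n=3$ and $k(X)\leq N-4$ throughout the chain, then
$h(X)\leq N-1$ throughout by Lemma \ref{lem:three}, which we have just excluded.
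\end{proof}

Taking $n=3$, $N=k+4$ and $m=7$ proves assertions a) and b) of the Theorem in
the Introduction.

\begin{rem}
Dubouloz and Lamy \cite{DL} suggest studying $\Aut(\A^3)$ through completions
with irreducible boundary. A klt completion $X$ of $\A^n$ with irreducible
boundary has class group $\mathbb Z$, and $K_X$ is negative on a general affine
line. It is therefore a Mori fiber space over a point, with $k(X)=0$ and
$h(X)=1$. By Theorem \ref{thm:main}, klt links preserving $\A^n$ between such
completions do not suffice to factor all automorphisms, for any $n\geq3$.
\end{rem}

\section{Automorphisms which factor through completions}

Let $\Gamma\subset\Aut(\A^3)$ be the set of automorphisms which factor into
Sarkisov links preserving $\A^3$. Precomposing all the embeddings of $\A^3$ with
an automorphism $f$ turns a factorization of $g$ into a chain from $\PP^3_f$ to
$\PP^3_{gf}$. So $\Gamma$ is a subgroup. For the same reason, if a completion
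$X\to B$ is joined to $\PP^3_{\mathrm{id}}$ by such links, then $\Gamma$
contains every automorphism of $\A^3$ which extends to an automorphism of $X$
over $B$. The following result is assertion c) of the Introduction.

\begin{thm}
The group $\Gamma$ contains the tame automorphisms and the Nagata automorphism,
and has uncountable index in $\Aut(\A^3)$. For every $d\geq1$, the subgroup
generated by $\Gamma$ and the automorphisms of degree at most $d$ is proper.
\end{thm}

\begin{proof}
The inclusions are proved in Examples \ref{ex:tame} and \ref{ex:nagata} below.
Take $n=3$, $N=4$ and $m=4d+7$. By Theorem \ref{thm:main}, the automorphisms
$g_\lambda$, $\lambda\in\C$, lie in distinct cosets of $\Gamma$.

Every $\PP^3_f$ is admissible, so it has a sign $\varepsilon(f)$. The
automorphisms $g$ such that $\varepsilon(gf)=\varepsilon(f)$ for all $f$ form a
subgroup. It does not contain $g_1$, and it contains $\Gamma$ by Lemma
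\ref{lem:three} and Proposition \ref{prop:invariance}. It remains to see that it
contains every $g$ of degree at most $d$.

Suppose that $\varepsilon(gf)\neq\varepsilon(f)$. Then some rational convex
combination $L$ of the hyperplane classes of $X=\PP^3_f$ and $\PP^3_{gf}$ has
$\beta(L)=0$. We have $\deg L\geq1$ and $\mu_X(L)\leq d/4$, so the balanced
polarization $\widetilde L=2L/\deg L$ satisfies $\mu_X(\widetilde L)\leq d/2$.
But $\mu_X(F)\geq1/4$, so Proposition \ref{prop:key} gives
$\mu_X(\widetilde L)>1+d/2$, a contradiction.
\end{proof}

\begin{example}\label{ex:tame}
Let $S$ be a smooth completion of $\A^2=\mathrm{Spec}\,\C[y,z]$ with simple
normal crossing boundary, and let $D$ be a divisor supported on this boundary.
The projective closure $X(S,D)\to S$ of the line bundle $\OO_S(D)$ is a
completion of $\A^3$, with $x$ as fiber coordinate over $\A^2$. The following are
Sarkisov links preserving $\A^3$:

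a) the elementary transformations centered on the zero section or the section at
infinity over a boundary curve, which add this curve to $D$ or subtract it;

b) the base change by the blow-up of a boundary point of $S$;

c) the contraction $X(\PP^2,\ell)\to\PP^3_{\mathrm{id}}$ of the section at
infinity, where $\ell$ is the line at infinity.

So every $X(S,D)$ is joined to $S\times\PP^1$, then to $\PP^2\times\PP^1$, and
finally to $\PP^3_{\mathrm{id}}$. The automorphism $(x+P(y,z),y,z)$ extends to
$X(\PP^2,d\ell)$ as soon as $d\geq\deg P$. Hence $\Gamma$ contains all tame
automorphisms.
\end{example}

\begin{example}\label{ex:nagata}
The Nagata automorphism, which is wild by \cite{SU}, is
\[
(x,y,z)\mapsto(x-2yq-zq^2,\;y+zq,\;z),\qquad q=xz+y^2 .
\]
An explicit Sarkisov factorization of it was computed by Kishimoto \cite{Ki}.
Here is a short argument which keeps track of $\A^3$.

Give the variables $v,y,q,x$ the weights $1,1,1,2$, and consider the
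hypersurface
\[
\{zx+y^2=qv\}\subset\PP(1,1,1,2)\times\A^1_z .
\]
It contains $\A^3$ as the open set $v\neq0$. Over $z\neq0$ it is the trivial
$\PP^2$-bundle with coordinates $[v:y:zq]$, and we use these coordinates to
extend it over $z=\infty$. The resulting fibration $X\to\PP^1$ has integral
fibers and relatively ample anti-canonical class. Its only singular point is of
type $\frac12(1,1,1)$, at $v=y=q=z=0$. So it is a terminal del Pezzo fibration
of degree $9$. The Nagata automorphism fixes $z$ and $q$, and is given by
weighted homogeneous formulas which are linear in $[v:y:zq]$. It therefore
extends to an automorphism of $X$ over $\PP^1$.

It remains to join $X$ to one of the bundles of Example \ref{ex:tame}. Let $Z_0$
be the blow-up of $X$ along the section $v=y=x=0$, which lies in the smooth
locus. Write $(v,y,x)=(ev',ey',ex')$. Over $\A^1_z$, the threefold $Z_0$ is the
quotient of
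\begin{equation}\label{eq:nagata}
\{zx'+y'^2e=v'q\}\subset\A^5\times\A^1_z
\end{equation}
by $\mathbb G_m^2$, after removing $\{e=q=0\}\cup\{x'=y'=v'=0\}$. The weights of
$e,q,x',y',v'$ are $(0,1)$, $(1,0)$, $(2,-1)$, $(1,-1)$, $(1,-1)$.

Crossing the wall spanned by $(2,-1)$, we remove instead
$\{e=q=x'=0\}\cup\{y'=v'=0\}$. This is a small modification
$Z_0\dashrightarrow Z_1$ which replaces the curve $\{z=y'=v'=0\}$ by the curve
$\{z=e=q=0\}$. Both are disjoint from $\A^3=\{ev'\neq0\}$. Equation
\eqref{eq:nagata} is linear in $(x',e,q)$, and its coefficients never vanish
simultaneously on $Z_1$. So $Z_1$ is a $\PP^1$-bundle over
$S=\PP^1_z\times\PP^1_{[v':y']}$, and $X\dashrightarrow Z_1$ is a Sarkisov link
over $\PP^1_z$ preserving $\A^3$.

Finally, perform one elementary transformation over each of the two boundary
lines $v'=0$ and $z=\infty$ of $S$, centered at the section given generically by
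$e=0$. Over $\A^1_z$, the new fiber coordinates are $[e:x']$. Near $z=\infty$,
the coordinates $[e:zq]$ are replaced by $[e:v'q]$, or equivalently, by
\eqref{eq:nagata}, by $[e:zx']$. The sections $x=0$ and $x=\infty$ have thus
become disjoint over the whole of $S$, and we have reached a bundle $X(S,D)$.
Hence the Nagata automorphism belongs to $\Gamma$.
\end{example}

\end{document}
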